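\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\KS}{KS}

\begin{document}
\title[The $p$-curvature conjecture on non-generic curves]{The $p$-curvature conjecture\\on curves of large transcendence degree}
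\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the $p$-curvature conjecture in rank $r$ on every curve of genus $g$ with $n$ punctures whose moduli point has transcendence degree at least $2g-3+n+r^2$, and on generic plane curves of degree at least $2r^2-1$. The proof compares two estimates for the height of the Frobenius descent of a connection.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
\subsection{\unskip}
This paper proves the Grothendieck--Katz $p$-curvature conjecture in low rank on a large class of curves that are not generic. Let $C$ be a smooth projective complex curve of genus $g\geq2$, and let $D\subset C$ be a set of $n\geq0$ points. An algebraic vector bundle with connection on $C\setminus D$, or a \emph{connection} for short, is defined over a finitely generated ring and can be reduced modulo almost every prime $p$. It has \emph{vanishing $p$-curvatures} if almost all of these reductions are spanned by horizontal sections.

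\begin{conjecture}[Grothendieck--Katz]\label{conj}
A connection with vanishing $p$-curvatures has finite monodromy.
\end{conjecture}

Write $\trdeg(C,D)$ for the dimension of the smallest subvariety of $\mathcal M_{g,n}$ that is defined over $\bar\Q$ and contains the moduli point of $(C,D)$. This number is $0$ for curves over $\bar\Q$ and $3g-3+n$ for generic curves. Patel, Shankar and Whang \cite{PSW} proved Conjecture \ref{conj} in rank two for generic curves. Our main result allows both higher rank and special moduli.

\begin{theorem}\label{main}
If $\trdeg(C,D)\geq 2g-3+n+r^2$, then Conjecture \ref{conj} holds for all connections of rank at most $r$ on $C\setminus D$.
\end{theorem}

Thus the conjecture holds in rank $r$ at the generic point of \emph{every} $\bar\Q$-subvariety of $\mathcal M_{g,n}$ of codimension at most $g-r^2$. Nothing is assumed about the degenerations or the monodromy of the corresponding family. For fixed $r$ the bound is within an additive constant of a natural barrier: for $n=0$, lowering it by $r^2+3$ would prove the conjecture in rank $r$ on all curves of genus two, including those over $\bar\Q$ (Proposition \ref{barrier}).

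The conjecture is known for Gauss--Manin connections \cite{Ka2}, for virtually solvable monodromy \cite{CC,Bo,An}, on certain locally symmetric varieties \cite{FK}, and for the privileged local systems of Esnault--Groechenig \cite{EG3}. On generic curves, Shankar \cite{Sh} showed that simple loops have finite monodromy. Landesman and Litt \cite{LL2} proved that a local system of rank less than $\sqrt{g+1}$ on a versal family has finite monodromy on the fibers. This settles the conjecture in that range for connections on a generic curve that are already known to be isomonodromic. Lam and Litt \cite{LaL1,LaL2} relate the conjecture to the arithmetic of isomonodromy.

\subsection{Mobile curves}
Choose a number field $k$, a smooth geometrically integral $k$-variety $B$, and a family $(C_b,D_b)_{b\in B}$ whose generic fiber becomes $(C,D)$ under an embedding of $K=k(B)$ in $\C$. For general $b$, the Kodaira--Spencer map
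\[
\KS\colon T_bB\to H^1(C_b,T_{C_b}(-D_b))
\]
has rank $\trdeg(C,D)$. Call a vector bundle on a curve \emph{nonpositive} if all its subsheaves have degree at most $0$.

\begin{definition}
The pair $(C,D)$ is \emph{$e$-mobile} if the following holds for all $b$ in a dense Zariski open subset of $B(\C)$. For every nonpositive bundle $A$ on $C_b$ of rank at most $e$ and every nonzero $s\colon T_{C_b}(-D_b)\to A$, the map
\[
H^1(s)\circ\KS\colon T_bB\to H^1(C_b,A)
\]
has rank greater than $h^0(A)$.
\end{definition}

This does not depend on $B$, so we may enlarge $K$ freely. Theorem \ref{main} is a case of the following.

\begin{theorem}\label{mobile}
If $(C,D)$ is $(r^2-1)$-mobile, then Conjecture \ref{conj} holds in rank at most $r$ on $C\setminus D$.
\end{theorem}

\subsection{Splitting of extensions}
The main difficulty is to show that a connection with vanishing $p$-curvatures is isomonodromic over $B$. In \cite{PSW} this is reduced to the conjecture that such connections are semisimple. We prove the case of that conjecture that is needed here.

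\begin{theorem}\label{split}
Let $(C,D)$ be $e$-mobile. Let $0\to\Oo\to U'\to U\to0$ be an exact sequence of connections on $C\setminus D$ with vanishing $p$-curvatures, where $U$ is irreducible of rank at most $e$. Then the sequence splits.
\end{theorem}

Here is the idea. Suppose the sequence does not split. Descend it along Frobenius and modify it at one point with a parabolic weight $1/\ell$. This gives a stable bundle for infinitely many $p$, and its height over $B$, divided by $p$, is $O(\ell^{-2})$ (Section \ref{s:descent}). These bundles have many sections. In characteristic zero, mobility forces every family of such bundles to have height at least a constant times $\ell^{-1}$ (Section \ref{s:pos}). Applying the second estimate to the Zariski closure of our bundles gives a contradiction (Section \ref{s:proof}).

Section \ref{s:local} follows the strategy of \cite{LL2}, and Lemmas \ref{rank} and \ref{localest} adapt the Kodaira--Spencer arguments of \cite{LL1,LL2}. The good reduction in Lemma \ref{good} goes back to \cite{Sh,PSW}. The current in Lemma \ref{current} is an analytic form of the relative Bogomolov inequality \cite{Mo1}; for a fixed fiber it appears in \cite{Te,BS}. The passage from volumes to heights is modeled on Zhang's inequality \cite{Zh}.

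\subsection{Some applications}
By a generic member of a class of curves we mean one that is generic over $\bar\Q$ within that class.

\begin{theorem}\label{special}
Let $r\geq2$. Conjecture \ref{conj} holds in rank at most $r$ on
\begin{enumerate}
\item a generic plane curve of degree $m\geq2r^2-1$;
\item a generic $j$-gonal curve of genus $g$, if $g\geq r^2$ and $2j-2\geq r^2$.
\end{enumerate}
\end{theorem}

In rank two this covers plane curves of degree at least $7$ and trigonal curves of genus at least $4$. Plane curves have codimension about $2g$, far outside the range of Theorem \ref{main}.

Our results do not cover curves over $\bar\Q$, or all ranks on a fixed generic curve. Theorem \ref{main} is empty for $g<r^2$, so it recovers the theorem of \cite{PSW} only for $g\geq4$.

\subsection{Results used}
Besides standard facts recalled where they are needed, we use the following.
\begin{itemize}
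\item[(K)] An integrable connection with vanishing $p$-curvatures has regular singularities and finite local monodromy along every boundary divisor \cite[Theorem 13.0]{Ka1}.
\item[(S)] Conjecture \ref{conj} holds if the monodromy is virtually solvable \cite{CC,Bo,An}.
\item[(I)] Let $j\colon X^\circ\to\bar X$ be a good compactification of a smooth quasi-projective variety. An irreducible local system $\V$ on $X^\circ$ with finite determinant, quasi-unipotent local monodromy and $H^1(\bar X,j_{!*}\End_0\V)=0$ is defined over the ring of integers of a number field \cite[Theorem 1.1]{EG1}. Here $\End_0$ denotes the trace-free part.
\item[(V)] If $T$ is a closed positive $(1,1)$-current on a projective manifold of dimension $m$, then $\vol([T])\geq\int T_{ac}^m$, where $T_{ac}$ is the absolutely continuous part \cite{Bou}.
\end{itemize}

\section{Local systems on mobile families}\label{s:local}
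In this section we prove Theorems \ref{main} and \ref{mobile}, assuming Theorem \ref{split}.

\subsection{The Kodaira--Spencer map}
\begin{lemma}\label{rank}
If $\trdeg(C,D)>2g-3+n+e$, then $(C,D)$ is $e$-mobile.
\end{lemma}

\begin{proof}
Let $A$ and $s$ be as in the definition. Let $L\subset A$ be the saturation of the image of $s$, of degree $-a\leq0$. Subsheaves of $A/L$ have degree at most $a$. The subsheaf generated by $H^0(A/L)$ therefore contains a trivial bundle of the same rank with quotient of length at most $a$. So $h^0(A/L)\leq a+e-1$. The map $H^1(T_{C_b}(-D_b))\to H^1(L)$ is onto, so the rank of $H^1(s)$ is
\[
h^1(A)-h^1(A/L)=g-1+a+h^0(A)-h^0(A/L)\geq g-e+h^0(A).
\]
The image of $\KS$ has codimension less than $g-e$, and the lemma follows.
\end{proof}

Thus Theorem \ref{mobile} implies Theorem \ref{main}.

\subsection{Archimedean and nonarchimedean bounds}
Let $X^\circ\to B$ be the family of punctured curves $C_b\setminus D_b$, viewed over $\C$.

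\begin{proposition}\label{finite}
Let $(C,D)$ be $(r^2-1)$-mobile. Let $\V$ be a local system of rank $r$ on $X^\circ$ with finite determinant, and with finite local monodromy along every boundary divisor of every smooth compactification. If $\V$ is irreducible on the fibers, then it has finite monodromy.
\end{proposition}

\begin{proof}
By Selberg's lemma, $\V$ has torsion-free monodromy on a finite \'etale Galois cover of $X^\circ$, with group $G$ say. Choose a smooth projective equivariant compactification $Y$ of this cover that maps to a good compactification $\bar X$ of $X^\circ$ and to a compactification of $B$. Then $\V$ extends to $Y$. For general $b$, the fiber $q\colon Y_b\to C_b$ is a smooth $G$-cover branched only over $D_b$. We claim:
\begin{itemize}
\item[($*$)] If $A$ is a nonpositive $G$-bundle on $Y_b$ of rank less than $r^2$, then every invariant section of $A\otimes\Omega^1_Y|_{Y_b}$ has zero image in $A\otimes\omega_{Y_b}$.
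\end{itemize}
Indeed, $A_0=(q_*A)^G$ is nonpositive, since $q^*A_0\subset A$. Taking invariants in the normal bundle sequence of $Y_b$ gives
\[
0\to T_{C_b}(-D_b)\to M\to T_bB\otimes\Oo\to0,
\]
whose boundary map is $\KS$. The section defines a map $M\to A_0$. Its restriction $s$ to $T_{C_b}(-D_b)$ satisfies $H^1(s)\circ\KS=0$, so $s=0$ by mobility.

\emph{Unitarity.} The local system $\V$ is semisimple on $Y$, so it has a pluriharmonic metric \cite{Co}. The associated Higgs bundle $(E,\theta)$ is canonical, hence equivariant, and $\tr\theta=0$. Its restriction to $Y_b$ is a semistable Higgs bundle \cite{Si}. Let $P\subset\End_0(E|_{Y_b})$ be the part of the Harder--Narasimhan filtration with positive slopes. By ($*$), applied to the quotient by $P$, the Higgs field on $Y_b$ takes values in $P$. It therefore preserves the Harder--Narasimhan filtration of $E|_{Y_b}$. So $E|_{Y_b}$ is semistable, $P=0$, and the Higgs field on $Y_b$ vanishes.

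Hence $\V$ is unitary on a fiber. The invariant Hermitian form is unique up to scale by irreducibility. As the fiber group is normal and $\det\V$ is finite, the form is preserved by $\pi_1(X^\circ)$.

\emph{Integrality.} By the decomposition theorem, $H^1(\bar X,j_{!*}\End_0\V)$ is a summand of $H^1(Y,\End_0\V)^G$. The local system $\End_0\V$ is unitary and has a real structure. So if this group is nonzero, the Hodge decomposition gives a nonzero invariant holomorphic $1$-form on $Y$ with values in $\End_0\V$. By ($*$) it restricts to zero on a general $Y_b$. Its components in the directions of $B$ are then invariant holomorphic sections of a flat unitary bundle on $Y_b$. Such sections are flat, and they vanish by irreducibility. This is a contradiction, so (I) applies.

Finally, every conjugate of $\V$ under $\operatorname{Aut}(\C)$ satisfies our hypotheses and so is unitary. An integral representation with all conjugates unitary has finite image.
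\end{proof}

\subsection{Proof of Theorem \ref{mobile}}
Let $V$ have rank at most $r$ and vanishing $p$-curvatures. By (S) it suffices to treat its irreducible subquotients. So assume that $V$ is irreducible and defined over $K$. By (S) again, $\det V$ has finite order.

Choose a nonconstant $x\in K(C)$ and write $\nabla=d/dx+M$ in a rational basis. Extend each $k$-derivation $\partial$ of $K$ to $K(C)$ by $\partial x=0$. As in \cite[\S4]{PSW}, consider the connection with matrix
\[
\begin{pmatrix}M&\partial M\\0&M\end{pmatrix}.
\]
If $\Phi$ is a fundamental matrix for $V$ modulo $p$, then $\left(\begin{smallmatrix}\Phi&\partial\Phi\\0&\Phi\end{smallmatrix}\right)$ is one for this connection, so its $p$-curvatures vanish. At a point outside $D$ its local monodromy is unipotent, hence trivial by (K). It is therefore a self-extension of $V$ on $C\setminus D$.

The corresponding extension of $\End V$ by $\Oo$ also has vanishing $p$-curvatures. Now $\End V$ is a direct sum of irreducible connections of rank at most $r^2-1$ (we may assume $r\geq2$). By Theorem \ref{split} the extension splits. This means that there is a rational matrix $M_\partial$ such that $\partial+M_\partial$ commutes with $\nabla$.

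By Schur's lemma $M_\partial$ is unique up to a scalar in $K$. We fix the scalar by requiring that the induced connection on $\det V$ has finite order on the total space. The curvature of the resulting connection commutes with $\nabla$ and has trace zero, so it vanishes. We obtain an integrable connection on the total space. In a basis regular at a given point of $C\setminus D$, the matrix $M_\partial$ solves a regular differential equation, so it has no pole there. After shrinking $B$ we thus get a local system $\V$ on $X^\circ$.

This integrable connection has vanishing $p$-curvatures too. Indeed, its $p$-curvature vanishes in the fiber direction. In the direction $\partial$ it is a trace-free horizontal endomorphism of $V$ modulo $p$, regular on a fixed projective Galois cover of $C$ on which $V$ has no singularities. By semicontinuity, such an endomorphism is scalar for large $p$, hence zero. So (K) shows that Proposition \ref{finite} applies to $\V$. \qed

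\section{Frobenius descent at the special fibers}\label{s:descent}
It remains to prove Theorem \ref{split}. If $U\cong\Oo$, it follows from (S). In Sections \ref{s:descent}--\ref{s:proof} we assume that $U\not\cong\Oo$ has rank exactly $e$ and that the sequence does not split, and we derive a contradiction.

Enlarge $K$ so that the sequence and the points of $D$ are defined over it, and so that there is a point $\sigma\in C(K)\setminus D$. Take $B$ to be smooth and projective, of dimension $t$, with a very ample class $H_B$; the family is now defined over an open subset. A \emph{test curve} is an intersection of $t-1$ hyperplane sections of $B$.

\subsection{An auxiliary connection}
Put $E=U'\oplus\Oo^e$. It has rank $\nu=2e+1$ and is an extension of $U$ by $\Oo^{e+1}$. Choose a linear section $\lambda\colon U_\sigma\to U'_\sigma$ and an isomorphism $\iota\colon U_\sigma\to K^e$, and put
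\[
\Lambda=\{(\lambda u,\iota u):u\in U_\sigma\}\subset E_\sigma.
\]
This is a complement to the fiber of $\Oo^{e+1}$.

\begin{lemma}\label{sub}
Every nonzero proper subconnection $E_1\subset E$ over $\bar K$ satisfies $\dim(E_{1,\sigma}\cap\Lambda)/\rk E_1<e/\nu$.
\end{lemma}

\begin{proof}
If $E_1\subset\Oo^{e+1}$, the intersection is zero. Otherwise $E_1$ maps onto $U$, so $E/E_1$ is a trivial connection. There is no nonzero map $U'\to\Oo$, so $E_1\supset U'$. Thus $E_1=U'\oplus\Oo^a$ with $a<e$, and the ratio is $a/(e+1+a)<e/\nu$.
\end{proof}

\subsection{Good reduction}
Choose a smooth projective model $X\to B$ of $C$ with a very ample divisor $H$. By resolution of singularities we may assume that the following form a simple normal crossing divisor: the closures of $D$ and $\sigma$, and the preimage of a divisor of $B$ outside which the family and the connection have good reduction. We work over an open set $B_1\subset B$ whose complement has codimension at least two, and shrink it as needed. We may then assume that $X\to B$ is log smooth.

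A \emph{stratum} is a component of $D\cup\sigma$, or a component of the intersection of two vertical components of the normal crossing divisor. A \emph{chart} consists of an open set $\{h\neq0\}$, with $h$ a section of a multiple of $H$, and a rational function $x$ such that $\partial=x\,d/dx$ generates the relative logarithmic tangent sheaf there. We use two kinds:
\begin{enumerate}
\item[(a)] charts on which $x$ is a unit;
\item[(b)] charts attached to a stratum $I$, on which $x$ is an equation of $I$ if $I$ is horizontal, and of one of the two vertical components through $I$ otherwise.
\end{enumerate}
Charts are taken disjoint from the horizontal strata to which they are not attached. In case (b), $\partial$ preserves the ideal of $I$ and acts as zero on $\Oo_I$. In both cases $\partial^p=\partial$ modulo $p$.

\begin{lemma}\label{good}
The connection $E$ extends to a vector bundle over $B_1$ with a relative logarithmic connection, regular along $\sigma$. On each chart of type \textup{(b)}, the operator induced by $\nabla_\partial$ on $E|_I$ is semisimple with rational eigenvalues. Along $D$ these may be taken in $[0,1)$.
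\end{lemma}

\begin{proof}
Along $D$ use (K) and Deligne's extension. At the generic point of a vertical component, with valuation $v$, choose a cyclic vector $w$ and write $\nabla_\partial^\nu w=\sum_{i<\nu}f_i\nabla_\partial^iw$. Modulo a large prime, the operator $\partial^\nu-\sum f_i\partial^i$ has a full set of solutions in the function field. It is therefore a product of factors $\partial-\partial u/u$. Each $\partial u/u$ is $v$-integral because $\partial$ is logarithmic. So the $f_i$ are $v$-integral, and $w,\dots,\nabla_\partial^{\nu-1}w$ span a stable lattice.

The reflexive sheaf defined by these lattices is locally free outside codimension three, hence over $B_1$ after shrinking. The connection preserves it because it does so in codimension one. The operator $R$ induced on $E|_I$ satisfies $R^p=R$ modulo almost all $p$. So it is semisimple, and its eigenvalues are rational by Kronecker's theorem.
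\end{proof}

We may assume that $\Lambda$ extends to a subbundle along $\sigma$. Fix finitely many charts on which $E$ is free, such that those of type (b) cover their strata and those of type (a) cover the complement of the strata. Let $N$ be a common denominator of all the eigenvalues in Lemma \ref{good}. All choices so far are independent of the next one.

\subsection{Marked bundles}
Fix an integer $\ell>eN$. Give $C$ the structure of an orbicurve with stabilizers of order $N$ at $D$ and $\ell$ at $\sigma$.

\begin{definition}
A \emph{marked bundle of level $\ell$} is a vector bundle $\cG$ on this orbicurve, or on another fiber of the family, that admits an exact sequence
\[
0\to\Oo^{e+1}\to\cG\to W(\sigma/\ell)\to0,
\]
where $W$ has rank $e$ and degree $0$, and the stabilizer of $\sigma$ acts trivially on the fiber of $W$.
\end{definition}

Such a bundle has slope $\beta=e/(\ell\nu)$. A subbundle of rank $i$ has degree $a/N+j/\ell$, with $a\in\Z$ and $0\leq j\leq e$. If this equals $i\beta$, then $a=0$ and $\nu$ divides $i$. So semistability and stability coincide for all bundles with the same degree and stabilizer actions as $\cG$.

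Enlarge $k$ to contain the $N\ell$-th roots of unity. Let $Y$ be the normalization of $X$ in the field generated by the $N\ell$-th roots of the functions $x$ of our charts. Let $G$ be the Galois group and $d=|G|$. The fibers of $Y\to B$ need not be connected. We regard bundles on the orbicurve as $G$-bundles on the corresponding fiber of $Y$. The divisor $S=\sigma/\ell$ is Cartier on $Y$, with local equation $y=x^{1/\ell}$.

Pull $E$ back to $Y$, and replace it along $D$ by the sheaf generated by the sections $x^{-\alpha}v$, where $v|_D$ is an eigenvector of $\nabla_\partial$ with eigenvalue $\alpha$. This gives a $G$-bundle $\bar E$ whose connection is regular on the generic fiber.

From now on we reduce modulo primes of $k$ with residue field $\F_p$, omitting finitely many, and extend scalars to $\bar\F_p$. We write $F$ for the resulting $\bar\F_p$-linear Frobenius morphisms. Implied constants may depend on $\ell$ but not on $p$. On each chart $\nabla_\partial^p=\nabla_\partial$, so
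\[
P_a=1-(\nabla_\partial-a)^{p-1}\qquad(a\in\F_p)
\]
is the projection of $E$ onto the $a$-eigenspace of $\nabla_\partial$.

Near $\sigma$, choose a basis $v_1,\dots,v_\nu$ of $E$ such that $v_1,\dots,v_e$ span $\Lambda$ along $\sigma$. Let $E_p\supset\bar E$ be the $G$-bundle that equals $\bar E$ away from $S$ and has near $S$ the horizontal basis
\begin{equation}\label{basis}
y^{-p}P_0v_1,\ \dots,\ y^{-p}P_0v_e,\ P_0v_{e+1},\ \dots,\ P_0v_\nu.
\end{equation}
It is independent of the choices, since a horizontal function vanishing along $\sigma$ is divisible by $x^p$. By Cartier's theorem \cite[Theorem 5.1]{Ka1}, the generic fiber of $E_p$ is the pullback under relative Frobenius of a bundle $\cG_p$. This is a marked bundle of level $\ell$ on the fiber over $F(\eta)$, where $\eta$ is the generic point of $B$ modulo $p$.

\begin{lemma}\label{stable}
For large $p$, the bundle $\cG_p$ is geometrically stable.
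\end{lemma}

\begin{proof}
A subbundle of $\cG_p$ is the saturation of a subbundle $W_1$ of the Frobenius descent of $\bar E$. Its degree is $\deg W_1+\dim(W_{1,\sigma}\cap\Lambda)/\ell$. If its slope is at least $\beta$, then $\deg W_1\geq0$, because $\deg W_1\in\frac1N\Z$ and $\ell>eN$. The Frobenius pullback of $W_1$ is a subconnection of $\bar E$ of degree $p\deg W_1$, so $\deg W_1=0$ for large $p$.

Subbundles of $\bar E$ of degree $0$ form a bounded family. If $\cG_p$ failed to be stable for infinitely many $p$, Chevalley's theorem would therefore give a subconnection in characteristic zero contradicting Lemma \ref{sub}.
\end{proof}

\subsection{Heights}
The line bundle $\Oo(pH)$ has a canonical connection, for which $p$-th powers of sections of $\Oo(H)$ are horizontal.

\begin{lemma}\label{generate}
There are an integer $c$ and an effective divisor $\Sigma$ on $B$, both independent of $p$, with the following property. The bundle $E_p(cpH-\Sigma)$ is globally generated, and it is contained in the subsheaf of $E_p(cpH+\Sigma)$ generated by the global horizontal sections.
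\end{lemma}

\begin{proof}
On each chart let $v$ run through a basis of $E$. On a chart of type (a), the horizontal sections $x^{-a}P_av$ with $0\leq a<p$ generate $E_p$. On a chart attached to $\sigma$, the sections \eqref{basis} generate it near $\sigma$.

On any other chart of type (b), take the horizontal sections $x^{-\alpha}P_\alpha v$, where $\alpha$ runs through the rational eigenvalues of Lemma \ref{good}. We have $\sum_\alpha P_\alpha v=v$ along $I$, so the $P_\alpha v$ generate $E$ near $I$. If $I\subset D$, our sections generate $\bar E$ near $I$. If $I$ is vertical, then $x$ divides a nonzero function on $B$ and the $\alpha$ are bounded. So for a suitable $\Sigma$ our sections lie in $E_p(\Sigma)$ and generate a sheaf containing $E_p(-\Sigma)$ near $I$.

The operator $\nabla_\partial$ raises the order of a pole along $\{h=0\}$ by a bounded amount. All these sections therefore have poles of order $O(p)$ there, and multiplying them by a bounded power of $h^p$ makes them global and keeps them horizontal. This proves the second assertion.

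The same argument, with $v$ in place of $x^{-\alpha}P_\alpha v$ on the vertical charts, shows that $E_p(cpH)$ is globally generated. Since $pH-\Sigma$ is base point free for large $p$, increasing $c$ gives the first assertion.
\end{proof}

Take a finite-dimensional $G$-stable space of horizontal sections that generates a subsheaf as in Lemma \ref{generate}. On a blow-up of $Y$ this space generates a vector bundle $\cA_p$, and
\begin{equation}\label{sandwich}
E_p(cpH-\Sigma)\subset\cA_p\subset E_p(cpH+\Sigma).
\end{equation}
Since $\dim Y=t+1$, any $\nu+t+1$ general sections in the space already generate $\cA_p$. Together with their translates they give an equivariant rational map from $Y$ to the Grassmannian $\Gr$ of rank $\nu$ quotients of the fixed representation $k[G]^{\nu+t+1}$. The tautological quotient $Q$ pulls back to $\cA_p$. On the generic fiber the map factors through relative Frobenius, and $Q$ pulls back to $\cG_p(cH)$ on the Frobenius twist.

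Fix an equivariant embedding of the generic fiber of $Y$ in a projective space $\bP$. The graph of the descended map is a $G$-invariant curve in $\bP\times\Gr$ whose Hilbert polynomial is independent of $p$. Let $\cH$ be the product of $B$ with the Hilbert scheme of such invariant curves, and let $\pi\colon\cH\to B$ be the projection. We have constructed rational maps
\[
z_p\colon B\dashrightarrow\cH\quad\text{modulo }p,\qquad \pi\circ z_p=F.
\]

For a bundle of rank $\nu$ put $s_2=c_1^2-c_2$ and
\[
\Delta=2\nu c_2-(\nu-1)c_1^2=(\nu+1)c_1^2-2\nu s_2=c_1^2-2\nu\operatorname{ch}_2.
\]
This class is unchanged by twisting with a line bundle. Let $f$ be the universal curve over $\cH$, let $\xi$ be the Segre--Pl\"ucker hyperplane class on $\bP\times\Gr$, and put
\[
\Theta=f_*\Delta(Q),\qquad \Psi=f_*(\xi^2)+\pi^*H_B.
\]
These are classes of line bundles compatible with base change. Indeed, $f_*c_1^2$ and $f_*\xi^2$ are Deligne pairings on the universal curve, and $f_*s_2$ is the Deligne pairing of $\Oo(1)$ on $\bP(Q)$ over it. Let $\sigma^2$ be the self-intersection of $\sigma$ on the surface $X_\Gamma$ over a general test curve $\Gamma$. It does not depend on $\ell$.

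\begin{proposition}\label{upper}
For a general test curve $\Gamma$ modulo $p$,
\[
\deg_\Gamma z_p^*\Theta\leq\frac{e(e+1)\,d\,|\sigma^2|}{\ell^2}\,p+O(1),\qquad \deg_\Gamma z_p^*\Psi=O(p).
\]
\end{proposition}

\begin{proof}
We compute on the surface $Y_\Gamma$ and its blow-ups. The quotient $E_p/\bar E$ has a filtration with graded pieces $\Lambda(jS)|_S$ for $1\leq j\leq p$. Hence $c_1(E_p)=c_1(\bar E)+peS$ and $\operatorname{ch}_2(E_p)=ep^2S^2/2+O(p)$. As $S^2=d\sigma^2/\ell^2$, we get
\[
\Delta(E_p)=-e(e+1)\,d\,\sigma^2p^2/\ell^2+O(p).
\]

Let $\cA_\pm=E_p(cpH\pm\Sigma)$. All three bundles in \eqref{sandwich} are nef on the surface. For nef bundles, $c_1^2$ and $s_2$ are the leading coefficients of the dimensions of the spaces of sections of the powers of the determinant and of the symmetric powers. So both increase under inclusions of bundles of the same rank. Also $c_1(\cA_+)^2-c_1(\cA_-)^2=O(p)$. Therefore
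\[
\Delta(\cA_p)\leq(\nu+1)c_1(\cA_+)^2-2\nu s_2(\cA_-)=\Delta(E_p)+O(p).
\]
The surface $Y_\Gamma$ maps rationally with degree $p$ to the pullback of the universal curve along $z_p|_\Gamma$. So $\deg_\Gamma z_p^*\Theta=\Delta(\cA_p)/p$, which gives the first estimate.

The class $\xi$ pulls back to the nef class $c_1(\cA_p)+pH'$, with $H'$ nef and independent of $p$. Its square is $O(p^2)$ by \eqref{sandwich}. This gives the second estimate.
\end{proof}

\section{Positivity in characteristic zero}\label{s:pos}
We now work over $\C$. Let $\omega_B$ be the Fubini--Study form of $H_B$. Fix a closed ball $\mathfrak B\subset B(\C)$, independent of $\ell$, over which $(C,D,\sigma)$ is a smooth family of pointed curves and the mobility condition holds. The constants $\kappa_i>0$ below do not depend on $\ell$.

\subsection{An estimate on one fiber}
A stable bundle on an orbicurve has a projectively flat Hermitian metric \cite{MS}. For a stable marked bundle $\cG$ we rescale it by a function so that it is flat away from $\sigma$. This gives a unitary local system on $C_b\setminus(D_b\cup\sigma)$, with connection $\nabla$. Let $\omega$ denote the canonical bundle of the orbicurve.

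\begin{lemma}\label{localest}
There is $\kappa_1$ such that the following holds for large $\ell$. Let $b\in\mathfrak B$, and let $\cG$ be a stable marked bundle of level $\ell$ on $C_b$. Then there are $w\in H^0(\cG)$ and $u\in H^0(\cG^\vee\otimes\omega)$ with
\[
\langle w,u\rangle=0,\qquad \big\||w|\,|u|\big\|_{L^2}\leq1,
\]
such that $q=\langle\nabla w,u\rangle$ lies in $H^0(\omega_{C_b}^2(D_b))$ and the linear form $\langle\KS(\cdot),q\rangle$ on $T_bB$ has norm at least $\kappa_1\ell^{-1/2}$.
\end{lemma}

\begin{proof}
Suppose not. Then there is a sequence of such bundles, with $\ell\to\infty$, for which every such pair $(w,u)$ gives a linear form of norm $o(\ell^{-1/2})$. Pass to a subsequence so that the base points converge to some $b$ and the exponents at $D$ are constant. Trivialize the family smoothly near $b$, and holomorphically on disjoint coordinate discs of radius $2$ about $D$ and $\sigma$. We may assume that the unitary local systems converge to some $\rho$. The exponents at $\sigma$ are $-\beta$ and $\gamma=1/\ell-\beta>\beta$, so $\rho$ has no monodromy there.

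\emph{The sections.} In a multivalued flat unitary frame near $\sigma$, a section $w$ of $\Oo^{e+1}\subset\cG$ has the form
\[
w=x^{-\beta}w_-(x)+x^{\gamma}w_+(x),
\]
with $w_-$ and $w_+$ holomorphic and valued in $\C^{e+1}$ and $\C^e$. The map $w\mapsto w_-(0)$ is an isomorphism. Put $w^\sharp=w-x^{-\beta}w_-(0)-x^\gamma w_+(0)$. Apply Stokes' theorem to $i\partial\bar\partial|w|^2=i\langle\nabla w,\nabla w\rangle$ outside the unit disc about $\sigma$, and expand in power series. There is no contribution from $D$, and we find
\begin{equation}\label{energy}
\|\nabla w\|^2_{C\setminus\{|x|<1\}}+\|\nabla w^\sharp\|^2_{\{|x|<1\}}=2\pi\big(\beta|w_-(0)|^2-\gamma|w_+(0)|^2\big).
\end{equation}

Choose a basis $w_0,\dots,w_e$ of these sections for which the vectors $w_{i,-}(0)$ are orthonormal and $w_{0,+}(0)=0$. This is possible because $e+1>e$. By \eqref{energy}, $|w_{i,+}(0)|\leq1$ and both norms on the left are $O(\sqrt\beta)$. So along a subsequence, uniformly on compact sets away from $D\cup\sigma$:
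\begin{itemize}
\item the $w_i$ converge to linearly independent flat sections $\hat w_i$ of $\rho$;
\item the forms $\nabla w_i/\sqrt\beta$ converge to $L^2$ holomorphic $1$-forms $s_i$ with values in $\rho$.
\end{itemize}
Here we use that $\nabla(w_i-w_i^\sharp)/\sqrt\beta$ tends to zero away from $\sigma$. The $L^2$ mass of $\nabla w_0^\sharp$ near $\sigma$, and of $\nabla w_0$ near $D$, does not concentrate: by the power series expansions, a disc of radius $\epsilon$ carries a fraction at most $\epsilon^{1/N}$ of it. Hence \eqref{energy} gives $\|s_0\|^2=2\pi$.

Dividing $d\langle w_0,w_i\rangle$ by $\sqrt\beta$ and passing to the limit shows that $\langle s_0,\hat w_i\rangle+\langle\hat w_0,s_i\rangle$ has zero periods. It is the sum of a holomorphic and an antiholomorphic form on $C_b$, so both vanish. Thus $s_0$ takes values in the orthogonal complement $\rho'$ of the $\hat w_i$, which has rank $e$.

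Let $A$ be the bundle on $C_b$ of locally bounded holomorphic sections of $\rho'$. It is nonpositive, and $s_0$ is a nonzero map $T_{C_b}(-D_b)\to A$. The space of $L^2$ holomorphic forms with values in $\rho'^\vee$ is $H^0(A^\vee\otimes\omega_{C_b})=H^1(A)^\vee$.

\emph{The forms.} Let $\mathcal U\subset H^0(\cG^\vee\otimes\omega)$ be the space of holomorphic $1$-forms with values in $W^\vee$ on the orbicurve with stabilizers at $D$ only. These forms annihilate all the $w_i$. Near $\sigma$ they have the shape
\[
u=(x^\beta u_-+x^{-\gamma}u_+)\,dx,
\]
with $u_\pm$ holomorphic. Since $\langle w_0,u\rangle=0$ and $w_{0,+}(0)=0$, the differential $\langle\nabla w_0,u\rangle$ is regular at $\sigma$. Also $\||w_0||u|\|_{L^2}=O(\|u\|_{L^2})$, uniformly in $\ell$.

The bundle $W$ and the local system $\rho'$ have degree zero and the same exponents at $D$. So Riemann--Roch gives $\dim\mathcal U\geq h^1(A)-h^0(A)$. As above, orthonormal families in $\mathcal U$ converge along a subsequence without loss of mass. The limit is a subspace of $H^1(A)^\vee$ of codimension at most $h^0(A)$.

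By mobility, this subspace contains a form $\hat u$ for which $\langle s_0,\hat u\rangle$ pairs nontrivially with $\KS(T_bB)$. Choose $u\in\mathcal U$ tending to $\hat u$. Then $\langle\nabla w_0,u\rangle/\sqrt\beta$ tends to $\langle s_0,\hat u\rangle$. The Kodaira--Spencer classes are represented by Beltrami differentials vanishing near $D\cup\sigma$, so the pairings converge too. As $\beta=e/(\ell\nu)$, this contradicts the choice of the sequence.
\end{proof}

\subsection{A positive current}
Call an irreducible subvariety $Z\subset\cH_\C$ \emph{admissible} if it dominates $B$ and its general point $z$ is the graph of a map $Y_{\pi(z)}\to\Gr$ under which $Q(-cH)$ pulls back to a stable marked bundle $\cG_z$ of level $\ell$. In the next lemma we replace $Z$ by a sufficiently high resolution, and assume that $\ell$ is large.

\begin{lemma}\label{current}
Let $Z$ be admissible. There are a dense open set $B^\circ\subset B$, an effective real divisor $Z_\infty$ on $Z$, and a closed positive current $\Omega$ in the class $\Theta-Z_\infty$ that is smooth over $B^\circ$. For general $z$ over $\mathfrak B$ there is a linear form $\lambda_z$ of norm one on $T_{\pi(z)}B$ such that
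\begin{equation}\label{pointwise}
\Omega\geq\frac{\kappa_2d}{\ell}\,\pi^*(i\lambda_z\wedge\bar\lambda_z)\quad\text{at }z.
\end{equation}
The constant $\kappa_2$ does not depend on $Z$.
\end{lemma}

\begin{proof}
Let $Z^\circ\subset Z$ be a dense open set over which the curves are smooth, the $\cG_z$ are stable marked bundles, and $h^0(\cG_z)$ is constant. Locally on $Z^\circ$, choose a smooth metric $h$ on the family of bundles that is $G$-invariant and projectively flat on each curve. Let $R$ be its curvature and $R_0$ the trace-free part. Define $\Omega$ on $Z^\circ$ as the fiber integral of the Chern form $\Delta(h)$, which is a positive multiple of $\tr(R_0\wedge R_0)$. Since $R_0$ vanishes on the fibers,
\begin{equation}\label{WP}
\Omega(v,\bar v)=\kappa_3\,\|\iota_vR_0\|^2_{L^2(Y_b)}\qquad(v\in T_zZ,\ b=\pi(z)),
\end{equation}
where the contraction uses any lift of $v$.

\emph{Extension.} Let $h_0$ be the standard metric on $Q$. The Deligne pairings defining $\Theta$ carry continuous metrics \cite{Mo2}, and the resulting curvature on $Z^\circ$ is $f_*\Delta(h_0)$. By the Bott--Chern formula,
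\[
\Omega=f_*\Delta(h_0)+dd^c\varphi,
\]
where $\varphi(z)$ is a positive multiple of Donaldson's functional of $h$ relative to $h_0$, in its conformally invariant form. This functional is zero at $h_0$ and is minimized by projectively flat metrics \cite{Do}. So $\varphi\leq0$. The local weights of the corresponding metric on $\Theta$ are thus plurisubharmonic on $Z^\circ$ and locally bounded above on $Z$. They extend, and give a closed positive current $T$ in the class $\Theta$.

Over a dense open set $B^\circ$, consider the relative moduli space of stable bundles with the degree and stabilizer actions of the $\cG_z$. It is smooth and projective over $B^\circ$, because semistability implies stability \cite{MS,Yo}. The construction of $\Omega$ defines a smooth form on it. After blowing up $Z$, the classifying map is a morphism over $B^\circ$, so $\Omega$ extends smoothly to $\pi^{-1}(B^\circ)$. There $T-\Omega$ is closed, of order zero, and supported on a proper subvariety. It is therefore a real divisor, which is effective because $T\geq0$. Let $Z_\infty$ be its closure. Then $T-[Z_\infty]$ is positive by Siu's decomposition, and is the required current.

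\emph{The lower bound.} Let $w$, $u$ and $q$ be given by Lemma \ref{localest} for $\cG_z$, and pull them back to $Y_b$. The section $w$ extends holomorphically to nearby fibers. Extend $v$ to a holomorphic vector field and lift it to a smooth $(1,0)$ vector field $\tilde v$ on the total space. Then $\mu=\bar\partial\tilde v|_{Y_b}$ represents the Kodaira--Spencer class of $Y_b$. For the Chern connection of $h$ we have, on $Y_b$,
\[
\bar\partial(\nabla_{\tilde v}w)=\iota_\mu\nabla w-(\iota_{\tilde v}R)w.
\]
Pair this with $u$ and integrate. Since $\langle w,u\rangle=0$, the scalar part of $R$ drops out, and $\langle\nabla w,u\rangle$ does not change when the metric is rescaled by a function. We obtain
\[
d\,|\langle\KS(\pi_*v),q\rangle|=\Big|\int_{Y_b}\langle(\iota_vR_0)w,u\rangle\Big|\leq\sqrt d\,\|\iota_vR_0\|_{L^2(Y_b)}.
\]
Together with \eqref{WP} and Lemma \ref{localest}, this gives \eqref{pointwise}.
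\end{proof}

\subsection{Bigness}
Write $Z_\Gamma$ for the preimage in $Z$ of a test curve $\Gamma$.

\begin{proposition}\label{lower}
There is $\kappa>0$ such that the following holds for all large $\ell$, all admissible $Z$ and all $\delta>0$. The class
\[
\Theta+\delta\Psi-\frac{\kappa d}{\ell}\,\pi^*H_B
\]
is big on $Z_\Gamma$ for a set of test curves $\Gamma$ of positive measure.
\end{proposition}

\begin{proof}
We may pass to the resolution of Lemma \ref{current}. Put $m=\dim Z-t$. The class $\Psi$ is the pullback of an ample class under the generically injective map from $Z$ to the product of $B$ with a Chow variety. So it contains a smooth semipositive form $\psi$ that is positive on a dense open set.

Put $\Omega_\delta=\Omega+\delta\psi$, a current in the class $\zeta=\Theta-Z_\infty+\delta\Psi$. On a general fiber $Z_b$ it is smooth and semipositive. Hence $\zeta|_{Z_b}$ is nef, with volume
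\[
\mathsf v=\int_{Z_b}\Omega_\delta^m>0.
\]
Over $\mathfrak B$, the inequality \eqref{pointwise} gives
\[
\Omega_\delta^{m+1}\wedge\pi^*\omega_B^{t-1}\geq(m+1)\frac{\kappa_2d}{t\ell}\,\Omega_\delta^m\wedge\pi^*\omega_B^t.
\]
By Crofton's formula, the integral of the left side over $\pi^{-1}(B^\circ)$ is the average over $\Gamma$ of the integrals of $\Omega_\delta^{m+1}$ over the parts of $Z_\Gamma$ above $B^\circ$. So by (V), for a set of $\Gamma$ of positive measure,
\[
\vol(\zeta|_{Z_\Gamma})>(m+1)\,\mathsf v\,\tau,\qquad\text{where }\tau=\frac{\kappa_2d}{2t\ell}\int_{\mathfrak B}\omega_B^t.
\]
Restricting sections to very general fibers, one fiber at a time, gives
\[
\vol\big(\zeta|_{Z_\Gamma}-\tau Z_b\big)\geq\vol(\zeta|_{Z_\Gamma})-(m+1)\,\tau\,\mathsf v>0.
\]
On $Z_\Gamma$ the class $\pi^*H_B$ is numerically $(H_B^t)Z_b$. Adding back the effective divisor $Z_\infty$ proves the proposition, with $\kappa=\tau\ell/(dH_B^t)$.
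\end{proof}

\section{Proof of Theorem \ref{split}}\label{s:proof}
Fix $\ell$ large enough for Proposition \ref{lower}, and such that
\begin{equation}\label{choice}
\ell\,\kappa\,H_B^t>e(e+1)\,|\sigma^2|.
\end{equation}
Spread out $\cH$ over a localization of the ring of integers of $k$, and regard each $z_p$ as a point of this scheme, namely the image of the generic point. Let $Z$ be a minimal closed subset containing infinitely many $z_p$, and discard the other primes. Then $Z$ is irreducible, and each proper closed subset of $Z$ contains only finitely many $z_p$.

Being the graph of a map that defines a stable marked bundle is a constructible condition. It holds at the $z_p$ by Lemma \ref{stable}, and hence at the generic point of $Z$. Since each $z_p$ dominates $B$ modulo $p$, the components of $Z_\C$ are admissible.

Fix a rational $\delta>0$. Decreasing $\kappa$ slightly, we may assume that it is rational. A set of positive measure contains a test curve that is generic over $k$. So by Proposition \ref{lower}, some positive multiple of
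\[
\Theta+\delta\Psi-\frac{\kappa d}{\ell}\,\pi^*H_B
\]
has a nonzero section on $Z_\Gamma$ for the generic test curve $\Gamma$.

Consider the scheme of pairs $(z,\Gamma)$ with $z\in Z$ and $\pi(z)\in\Gamma$, where $\Gamma$ is given by a linear subspace. It is a Grassmann bundle over $Z$. Our section spreads out over an open set of the parameters $\Gamma$, and is nonzero on a dense open subset of this scheme. The image of that subset in $Z$ contains all but finitely many $z_p$.

Modulo $p$, the map $z_p$ sends a test curve $\Gamma$ into $Z_{F(\Gamma)}$. Frobenius is a bijection from the test curves through $b$ to those through $F(b)$. So for large $p$ and general $\Gamma$, the section is not identically zero along $z_p(\Gamma)$. Since $z_p^*\pi^*H_B=pH_B$, it follows that
\[
\deg_\Gamma z_p^*\Theta+\delta\deg_\Gamma z_p^*\Psi\geq\frac{\kappa d}{\ell}\,p\,H_B^t.
\]
Divide by $p$ and apply Proposition \ref{upper}. Letting $p\to\infty$ and then $\delta\to0$ gives
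\[
\frac{e(e+1)\,d\,|\sigma^2|}{\ell^2}\geq\frac{\kappa d}{\ell}\,H_B^t,
\]
which contradicts \eqref{choice}. This proves Theorem \ref{split}, and with it Theorems \ref{main} and \ref{mobile}. \qed

\section{Plane curves and other special loci}
The $j$-gonal locus has dimension $\min(3g-3,\,2g+2j-5)$, so Theorem \ref{special}(2) follows from Theorem \ref{main}. Theorem \ref{special}(1) follows from Theorem \ref{mobile} and the next lemma.

\begin{lemma}
A generic plane curve of degree $m\geq\max(6,2e+1)$ is $e$-mobile.
\end{lemma}

\begin{proof}
Let $C$ be any smooth plane curve of degree $m$, with normal bundle $L=\Oo_C(m)$. Then $2g-2=m^2-3m$ and $h^0(L)=(m^2+3m)/2$. The Kodaira--Spencer map is the boundary map of
\[
0\to T_C\to T_{\bP^2}|_C\to L\to0.
\]
Given $s\colon T_C\to A$ as in the definition of mobility, push out along $s$ to get $0\to A\to\cA\to L\to0$. The map $H^0(L)\to H^1(A)$ has rank $h^0(L)-h^0(\cA)+h^0(A)$. So we must show that $h^0(\cA)<h^0(L)$. Note that all subsheaves of $\cA$ have degree at most $m^2$.

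Clifford's theorem for vector bundles \cite{BGN} says that $h^0\leq\frac12\deg+\rk$ for a semistable bundle with slope in $[0,2g-2]$. If all Harder--Narasimhan slopes of $\cA$ are at most $2g-2$, it gives $h^0(\cA)\leq m^2/2+e+1<h^0(L)$.

Otherwise the maximal destabilizing subsheaf $M\subset\cA$ has slope greater than $m^2-3m\geq m^2/2$, so it is a line bundle. It maps isomorphically onto $L(-P)$ for an effective divisor $P$ of degree $a<3m$. The extension splits over $L(-P)$, so $s$ induces a nonzero map $T_{\bP^2}|_C(-P)\to A$. As $T_{\bP^2}(-1)$ is globally generated and $A$ is nonpositive, $a\geq m$.

The bundle $M$ is nonspecial, so $h^0(M)=h^0(L)-a$. Subsheaves of $\cA/M$ have degree at most $a\leq2g-2$, so $h^0(\cA/M)\leq a/2+e$. Hence $h^0(\cA)\leq h^0(L)-m/2+e<h^0(L)$.
\end{proof}

Finally, we show that the bound in Theorem \ref{main} cannot be lowered much without reaching curves over number fields.

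\begin{proposition}\label{barrier}
Fix $g\geq4$ and $r\geq1$. Suppose that Conjecture \ref{conj} holds in rank $r$ on every projective curve of genus $g$ with $\trdeg\geq2g-6$. Then it holds in rank $r$ on every projective curve of genus two.
\end{proposition}

\begin{proof}
Let $C_0$ have genus two. Let $C\to C_0$ be a double cover branched at $2g-6$ points that are algebraically independent over a field of definition of $C_0$. Then $C$ has genus $g$. By de Franchis' theorem it has only finitely many nonconstant maps to $C_0$, so its moduli point has transcendence degree at least $2g-6$. Pullback to $C$ preserves the rank and the vanishing of $p$-curvatures, and a connection has finite monodromy if its pullback does.
\end{proof}

\begin{thebibliography}{LaL2}
\bibitem[An]{An} Y. Andr\'e, \emph{Sur la conjecture des $p$-courbures de Grothendieck--Katz et un probl\`eme de Dwork}, in Geometric aspects of Dwork theory, de Gruyter, 2004.
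\bibitem[BGN]{BGN} L. Brambila-Paz, I. Grzegorczyk and P. Newstead, \emph{Geography of Brill--Noether loci for small slopes}, J. Algebraic Geom. 6 (1997).
\bibitem[Bo]{Bo} J.-B. Bost, \emph{Algebraic leaves of algebraic foliations over number fields}, Publ. Math. IH\'ES 93 (2001).
\bibitem[Bou]{Bou} S. Boucksom, \emph{On the volume of a line bundle}, Internat. J. Math. 13 (2002).
\bibitem[BS]{BS} I. Biswas and G. Schumacher, \emph{The Weil--Petersson current for moduli of vector bundles and applications to orbifolds}, arXiv:1509.00304.
\bibitem[CC]{CC} D. V. Chudnovsky and G. V. Chudnovsky, \emph{Applications of Pad\'e approximations to the Grothendieck conjecture on linear differential equations}, Lecture Notes in Math. 1135, Springer, 1985.
\bibitem[Co]{Co} K. Corlette, \emph{Flat $G$-bundles with canonical metrics}, J. Differential Geom. 28 (1988).
\bibitem[Do]{Do} S. K. Donaldson, \emph{Anti self-dual Yang--Mills connections over complex algebraic surfaces and stable vector bundles}, Proc. London Math. Soc. 50 (1985).
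\bibitem[EG18]{EG1} H. Esnault and M. Groechenig, \emph{Cohomologically rigid local systems and integrality}, Selecta Math. 24 (2018).
\bibitem[EG26]{EG3} H. Esnault and M. Groechenig, \emph{The Grothendieck--Katz conjecture for privileged local systems}, arXiv:2606.16873.
\bibitem[FK]{FK} B. Farb and M. Kisin, \emph{The Grothendieck--Katz conjecture for certain locally symmetric varieties}, arXiv:0807.1152.
\bibitem[Ka1]{Ka1} N. Katz, \emph{Nilpotent connections and the monodromy theorem}, Publ. Math. IH\'ES 39 (1970).
\bibitem[Ka2]{Ka2} N. Katz, \emph{Algebraic solutions of differential equations ($p$-curvature and the Hodge filtration)}, Invent. Math. 18 (1972).
\bibitem[LaL1]{LaL1} Y. H. J. Lam and D. Litt, \emph{Algebraicity and integrality of solutions to differential equations}, arXiv:2501.13175.
\bibitem[LaL2]{LaL2} Y. H. J. Lam and D. Litt, \emph{$p$-curvature and non-abelian cohomology}, arXiv:2601.07933.
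\bibitem[LL1]{LL1} A. Landesman and D. Litt, \emph{Geometric local systems on very general curves and isomonodromy}, J. Amer. Math. Soc. 37 (2024).
\bibitem[LL2]{LL2} A. Landesman and D. Litt, \emph{Canonical representations of surface groups}, Ann. of Math. 199 (2024).
\bibitem[Mo1]{Mo1} A. Moriwaki, \emph{Relative Bogomolov's inequality and the cone of positive divisors on the moduli space of stable curves}, J. Amer. Math. Soc. 11 (1998).
\bibitem[Mo2]{Mo2} A. Moriwaki, \emph{The continuity of Deligne's pairing}, Internat. Math. Res. Notices (1999).
\bibitem[MS]{MS} V. Mehta and C. S. Seshadri, \emph{Moduli of vector bundles on curves with parabolic structures}, Math. Ann. 248 (1980).
\bibitem[PSW]{PSW} A. Patel, A. N. Shankar and J. P. Whang, \emph{The rank two $p$-curvature conjecture on generic curves}, arXiv:1811.04538.
\bibitem[Sh]{Sh} A. N. Shankar, \emph{The $p$-curvature conjecture and monodromy about simple closed loops}, arXiv:1610.05674.
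\bibitem[Si]{Si} C. Simpson, \emph{Higgs bundles and local systems}, Publ. Math. IH\'ES 75 (1992).
\bibitem[Te]{Te} A. Teleman, \emph{Families of holomorphic bundles}, arXiv:0704.2629.
\bibitem[Yo]{Yo} K. Yokogawa, \emph{Compactification of moduli of parabolic sheaves and moduli of parabolic Higgs sheaves}, J. Math. Kyoto Univ. 33 (1993).
\bibitem[Zh]{Zh} S. Zhang, \emph{Positive line bundles on arithmetic varieties}, J. Amer. Math. Soc. 8 (1995).
\end{thebibliography}

\end{document}
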